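\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainresult}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\M}{\overline{M}}
\newcommand{\Mg}{\overline{\mathcal{M}}_g}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Stability of Kodaira--Spencer extensions]{Stability of Kodaira--Spencer extensions and inseparable parameterizations of moduli of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

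\begin{abstract}
We study the stability of the Kodaira--Spencer extension of a family of curves in characteristic $p$. We show that a semi-stable fibration with non-zero Kodaira--Spencer class either satisfies an inequality of Bogomolov--Miyaoka--Yau type or carries a canonical multisection of small degree. For genus $g$ larger than a constant independent of $p$, this gives a height inequality on a Zariski open subset of $M_g$. It follows that the moduli space of genus $g$ curves with level $n\geq 3$ structure is not purely inseparably uniruled in any characteristic prime to $n$. The same holds for $M_g$ itself if the ruling is required to consist of semi-stable pencils.
\end{abstract}

\maketitle

\section{Introduction}

A general curve of genus $5$ is cut out by a net of quadrics in $\PP^4$, so it can be written down with free parameters. Fedorchuk and Smyth \cite{FS} use this presentation to find the last step of the log minimal model program for $\M_5$, and to compute its moving slope. Over $\CC$, no such presentation exists for $g\geq 24$, because $M_g$ is then of general type \cite{HM, EH}.

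In characteristic $p$, pluricanonical forms obstruct only separable parameterizations, and a variety of general type can be the image of a projective space under a purely inseparable map. Ruling out such maps calls for other methods. The closest earlier result that we know is due to Sawin \cite{Sawin}, who proves that $\M_{1,n}$ is not uniruled when $p\geq 11$ and $n$ is large. In this paper, we give an obstruction that applies to unpointed curves of large genus in all characteristics at once.

Let $k$ be an algebraically closed field of characteristic $p>0$, and let $B$ be a smooth projective curve of genus $h$ over $k$. By a \emph{semi-stable fibration} $f\colon X\to B$ we mean the minimal regular model of a smooth, geometrically connected curve $C$ of genus $g\geq 2$ over $k(B)$ that has semi-stable reduction everywhere. Its Kodaira--Spencer class is the class of the extension
\begin{equation}\label{E:KS}
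0\to \O_C\to \Omega^1_{C/k}\to \omega_C\to 0 .
\end{equation}
We write $\kappa=\omega_{X/B}^2$. For a finite set $S\subset B$, we put $b_S=2h-2+|S|$ and let $\delta_S$ be the number of nodes of the fibers over $B\smallsetminus S$.

\begin{mainresult}\label{MT1}
Let $f$ be a semi-stable fibration with non-zero Kodaira--Spencer class, and let $S\subset B$ be finite.
\begin{enumerate}
\item If the vector bundle $\Omega^1_{C/k}$ on $C$ is semi-stable, then
\[
\kappa\leq \frac{4p^2}{p^2-1}\bigl(\delta_S+(g-1)b_S\bigr).
\]
\item Otherwise, its maximal destabilizing subbundle maps isomorphically onto $\omega_C(-D_f)$, where $D_f$ is an effective divisor on $C$ of degree $1\leq d\leq g-2$, and
\[
\kappa\leq \frac{4(g-1)^2}{d^2}\bigl(\delta_S+d\,b_S\bigr).
\]
\end{enumerate}
\end{mainresult}

When $S$ is the set of critical values of $f$, Szpiro \cite{Szpiro} bounds $\kappa$ by $4g(g-1)b_S$. Main Theorem \ref{MT1} shows that a coefficient quadratic in $g$ is needed only when $C$ has a closed point of bounded degree. If $C$ has no closed point of degree less than $g-1$ and $h\geq 1$, then taking $S=\emptyset$ gives $c_1^2(X)\leq \frac{4p^2}{p^2-1}c_2(X)$. Inequalities with better constants are known for surfaces that lift modulo $p^2$ \cite{Langer15} and for Hodge--Witt surfaces \cite{SX}. We assume neither, since nothing of the kind is known about the surfaces that an inseparable uniruling would produce.

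Bakker and Grushevsky \cite{BG} have recently proved that the slope of $\M_g$ tends to zero. Their theorem allows us to remove the singular fibers from the inequality altogether.

\begin{mainresult}\label{MT2}
There are absolute constants $g_0$ and $c_0>0$ with the following property. Let $g\geq g_0$ and $\eps=c_0/\log g$. For every prime $p$, there is a proper closed subset $Z\subset M_g$, defined over $\FF_p$, such that:
\begin{enumerate}
\item Let $f$ be a semi-stable fibration with non-zero Kodaira--Spencer class whose generic fiber is not in $Z$. Then either
\[
\kappa\leq \frac{8}{\eps}(g-1)(h-1),
\]
or $\Omega^1_{C/k}$ is unstable and $\deg D_f<\eps(2g-2)$. If $h\leq 1$, the second alternative holds.
\item Let $K$ be a global field of characteristic $p$. The genus $g$ curves over $K$ that have semi-stable reduction everywhere, and no closed point of degree less than $\eps(2g-2)$, are not Zariski dense in $M_g$.
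\end{enumerate}
\end{mainresult}

The first alternative in Part (1) is a height inequality of Lang--Vojta type. The second alternative produces a point of small degree, and the generic curve has no such points. This leads to our result on parameterizations. For $n\geq 3$ prime to $p$, let $M_g[n]$ be the moduli space over $k$ of smooth curves with a symplectic level $n$ structure. Set $M_g[1]=M_g$.

\begin{mainresult}\label{MT3}
Let $g\geq g_0$ and $\eps=c_0/\log g$, and let $p$ be any prime.
\begin{enumerate}
\item Let $\mathcal{B}\to T$ be a smooth projective family of curves of genus $0$ or $1$ over a variety of dimension $3g-4$, and let $\varphi\colon \mathcal{B}\dra M_g[n]$ be dominant. Suppose that $n\geq 3$, or that $n=1$ and the induced curve has semi-stable reduction over the geometric generic fiber of $\mathcal{B}\to T$. Then the separable degree of $\varphi$ exceeds $1/(4\eps)$, which is greater than $1$.

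In particular, $M_g[n]$ is not purely inseparably uniruled for any $n\geq 3$.
\item If $n\geq 3$, then the differential of any dominant rational map $\PP^N\dra M_g[n]$ has generic rank at most $4\eps(g-1)$.
\end{enumerate}
\end{mainresult}

These results fall short of the statement one would like, namely that $M_g$ is not uniruled in characteristic $p$ for large $g$. There are two gaps. We do not exclude unirulings of large separable degree, and for $n=1$ we do not treat pencils with non-semi-stable fibers. On the other hand, the bound on the genus is uniform in $p$ and $n$, and the primes $2$ and $3$ are included.

The paper is organized as follows. In Section \ref{S:stability}, we treat semi-stable and unstable Kodaira--Spencer extensions in turn (Propositions \ref{P:semistable} and \ref{P:unstable}). In Section \ref{S:generic}, we show that general curves lie only on families of small slope (Proposition \ref{P:slope}), and that the generic curve has no points of small separable degree (Proposition \ref{P:points}). Section \ref{S:proofs} deduces Main Theorems \ref{MT1}, \ref{MT2} and \ref{MT3}.

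\section{Stability analysis}\label{S:stability}

\subsection{Preliminaries}
We use two known results. Write $\Fr$ for the absolute Frobenius.

\begin{theorem}[Szpiro \cite{Szpiro}]\label{T:szpiro}
If $f\colon X\to B$ is a non-isotrivial semi-stable fibration, then $\omega_{X/B}$ is nef and $\kappa>0$.
\end{theorem}

\begin{theorem}[Shepherd-Barron {\cite[Theorem 1]{SB}}]\label{T:SB}
Let $V$ be a rank $2$ vector bundle on a smooth projective surface over $k$, with $c_1(V)^2>4c_2(V)$. Then for some $e\geq 0$ there is an exact sequence
\[
0\to L\to \Fr^{e*}V\to \mathcal{I}\otimes M\to 0,
\]
where $L$ and $M$ are line bundles, $\mathcal{I}$ is an ideal of finite colength, and $L-M$ has positive square and positive degree on ample divisors.
\end{theorem}

\subsection{Notation and conventions}
In this section, $f\colon X\to B$ is a semi-stable fibration with non-zero Kodaira--Spencer class. In particular, $f$ is not isotrivial. We write $\omega=\omega_{X/B}$ and let $F$ be the numerical class of a fiber. Stability of a bundle on $C$ is tested with subbundles defined over $k(B)$.

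Fix a finite set $S\subset B$ and define
\[
V:=\Omega^1_X\bigl(\log f^{-1}(S)\bigr)\otimes f^*\bigl(\Omega^1_B(S)\bigr)^{-1},
\qquad W:=\omega\otimes f^*\bigl(\Omega^1_B(S)\bigr)^{-1}.
\]
Let $\mathcal{J}$ be the ideal of the reduced set of nodes of the fibers over $B\smallsetminus S$. The local equation $zw=t$ of a node gives an exact sequence
\begin{equation}\label{E:V}
0\to \O_X\to V\to \mathcal{J}\otimes W\to 0,
\end{equation}
which restricts to \eqref{E:KS} on $C$. Hence
\begin{equation}\label{E:chern}
c_1(V)=W\equiv\omega-b_SF,\qquad c_2(V)=\delta_S,\qquad W^2=\kappa-4(g-1)b_S.
\end{equation}

\begin{lemma}\label{L:hodge}
Let $A$ be a $\QQ$-divisor on $X$ and set $x=A\cdot F/(2g-2)$. Then
\[
A^2\leq 2x\,(\omega\cdot A)-x^2\kappa.
\]
\end{lemma}
\begin{proof}
The class $A-x\omega$ is orthogonal to the non-zero isotropic class $F$. By the Hodge index theorem, $(A-x\omega)^2\leq 0$.
\end{proof}

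\subsection{Semi-stable extensions}
Bounding the failure of Bogomolov's inequality by means of the Cartier connection is an idea of Shepherd-Barron \cite{SB}, developed by Langer \cite{Langer04}. We apply it to stability on the generic fiber.

\begin{prop}\label{P:semistable}
If $V|_C$ is semi-stable, then $W^2-4\delta_S\leq \kappa/p^2$.
\end{prop}

\begin{proof}
Since $\kappa>0$, we may assume $W^2>4\delta_S$. The class $L-M$ given by Theorem \ref{T:SB} has positive degree on $F$, by the Hodge index theorem. Thus $(\Fr^{e*}V)|_C$ is unstable for some $e$. Take the smallest such $e$. Then $e\geq 1$, and we set $q=p^e$.

We now let $L\subset \Fr^{e*}V$ denote the saturated extension of a destabilizing line bundle on $C$. It is reflexive, hence invertible. The quotient has the form $\mathcal{I}\otimes M$, with $M$ invertible and $\mathcal{I}$ of finite colength. We have
\[
L+M\equiv qW,\qquad L\cdot M\leq q^2\delta_S,\qquad L\cdot F>M\cdot F.
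\]
The class $A:=(L-M)/q$ therefore satisfies
\begin{equation}\label{E:lower}
A^2\geq W^2-4\delta_S\qquad\text{and}\qquad x:=\frac{A\cdot F}{2g-2}>0.
\end{equation}

The canonical connection on $\Fr^*\bigl(\Fr^{(e-1)*}V\bigr)$ induces an $\O_X$-linear map
\[
\beta\colon L\to M\otimes\Omega^1_X .
\]
If $\beta$ were zero, then by Cartier descent \cite[Theorem 5.1]{Katz} the sheaf $L$ would be the pullback of a subsheaf of $\Fr^{(e-1)*}V$. That subsheaf would be destabilizing on $C$, against the minimality of $e$. So $\beta\neq 0$.

On $C$, the kernel of $M\otimes\Omega^1_X\to M\otimes\omega$ is isomorphic to $M|_C$. It receives no non-zero map from $L|_C$, which has larger degree. Thus $\beta$ induces a non-zero map $L\to M\otimes\omega$, and $\omega-qA$ is effective. As $\omega$ is nef, we get $\omega\cdot A\leq\kappa/q$. Lemma \ref{L:hodge} now yields
\[
A^2\leq\Bigl(\frac{2x}{q}-x^2\Bigr)\kappa\leq\frac{\kappa}{q^2}\leq\frac{\kappa}{p^2}.
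\]
Together with \eqref{E:lower}, this proves the proposition.
\end{proof}

\subsection{Unstable extensions}
In the unstable case, the Kodaira--Spencer class is supported on a divisor of small degree, in the sense of \cite{GA}.

\begin{prop}\label{P:unstable}
Suppose $V|_C$ is unstable. Then its maximal destabilizing subbundle maps isomorphically onto $\omega_C(-D_f)$, where $D_f$ is effective of degree $1\leq d\leq g-2$. The Kodaira--Spencer class lies in the kernel of $\HH^1(C,T_C)\to\HH^1(C,T_C(D_f))$. With $x=d/(2g-2)$, we have
\[
x^2\kappa\leq\delta_S+d\,b_S .
\]
\end{prop}

\begin{proof}
Let $L\subset V$ be the saturated extension of the maximal destabilizing subbundle. It is a line bundle with $L\cdot F\geq g$, so it does not map into the subsheaf $\O_X$ in \eqref{E:V}. The composition $L\to W$ is therefore non-zero, and $L=W(-D)$ for an effective divisor $D$ on $X$.

Put $D_f=D|_C$ and $d=D\cdot F$, so that $d\leq g-2$. The extension \eqref{E:KS} splits after pullback to $\omega_C(-D_f)$, which is the assertion about the Kodaira--Spencer class. Since this class is non-zero, $d\geq 1$.

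The quotient $V/L$ is torsion-free, so $c_2(V)\geq L\cdot D$. Using \eqref{E:chern} and Lemma \ref{L:hodge}, we obtain
\[
\delta_S+d\,b_S\ \geq\ \omega\cdot D-D^2\ \geq\ (1-2x)\,\omega\cdot D+x^2\kappa .
\]
Finally, $x<1/2$ and $\omega\cdot D\geq 0$.
\end{proof}

\begin{remark}\label{R:canonical}
The maximal destabilizing subbundle is unique. Hence $D_f$ is preserved by every automorphism of the scheme $C$ that lies over an automorphism of $k(B)$ carrying $k$ onto itself.
\end{remark}

\section{Geometry of the general curve}\label{S:generic}

\subsection{Families of small slope}
For a semi-stable fibration, let $\lambda=\deg f_*\omega_{X/B}$ and let $\delta=\delta_\emptyset$ be the total number of nodes. These are the degrees of the classes on $\Mg$ with the same names, and $12\lambda=\kappa+\delta$.

\begin{theorem}[Bakker--Grushevsky {\cite[Theorem 1.1]{BG}}]\label{T:BG}
There is an absolute constant $c_1$ such that, over $\CC$,
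\[
\inf\{s\in\QQ : s\lambda-\delta\text{ is effective on }\Mg\}\leq \frac{c_1}{(\log g)^2}.
\]
\end{theorem}

We set $c_0=2\sqrt{c_1}$ and $\eps=c_0/\log g$. We fix $g_0\geq 3$ such that $\eps<1/4$ for all $g\geq g_0$.

\begin{prop}\label{P:slope}
Let $g\geq g_0$. For every prime $p$, there is a proper closed subset $Z\subset M_g$ over $\FF_p$ with the following two properties. It contains all curves with non-trivial automorphisms, and
\[
\delta\leq \tfrac12\eps^2\kappa
\]
for every non-isotrivial semi-stable fibration whose generic fiber is not in $Z$.
\end{prop}

\begin{proof}
By Theorem \ref{T:BG}, there are a rational number $s$ with $0<s\leq\eps^2/2$ and an integer $m>0$ such that the line bundle $\mathcal{L}=\O(ms\lambda-m\delta)$ has a non-zero section over $\CC$. The stack $\Mg$ is smooth and proper over $\ZZ$, with geometrically irreducible fibers \cite{DM}, and $\mathcal{L}$ is defined over $\ZZ$. By flat base change, $\HH^0(\overline{\mathcal M}_{g,\ZZ},\mathcal{L})$ is a non-zero free abelian group of finite rank.

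A section not divisible by $p$ has non-zero reduction modulo $p$. Let $Z$ be the union of its zero locus in $M_g$ with the locus of curves having non-trivial automorphisms. If the generic fiber of $f$ is not in $Z$, then $\mathcal{L}$ has non-negative degree on $B$. Hence $12\delta\leq s(\kappa+\delta)$, and so $\delta\leq s\kappa$.
\end{proof}

\subsection{Frobenius descent}
The following standard lemma reduces us to non-zero Kodaira--Spencer classes.

\begin{lemma}\label{L:descent}
Let $K$ be the function field of a smooth projective geometrically connected curve over a perfect field $k_0$ of characteristic $p$. Let $C/K$ be a non-isotrivial smooth curve of genus $g\geq 3$, with semi-stable reduction everywhere and with trivial geometric automorphism group. Let $K_0\subset K$ be the residue field of its moduli point in $M_{g,k_0}$, and let $K_1$ be the separable closure of $K_0$ in $K$.

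Then $K_1=K^{p^e}$ for some $e\geq 0$. Moreover, $C$ is the base change of a curve $C_1/K_1$ with semi-stable reduction everywhere and non-zero Kodaira--Spencer class.
\end{lemma}

\begin{proof}
The field $K_0$ is transcendental over $k_0$, so $K/K_1$ is finite and purely inseparable. Therefore $K_1=K^{p^e}$. The locus of automorphism-free curves is a fine moduli space, and we let $C_1$ be the pullback of its universal curve to $K_1$.

The Kodaira--Spencer class of $C_1$ is dual to the map $\Omega^1_{M_g}\otimes K_1\to\Omega^1_{K_1/k_0}$. This map is surjective because $K_1/K_0$ is separable. Finally, semi-stable reduction is equivalent to the unipotence of inertia on the $\ell$-adic Tate module of the Jacobian, for $\ell\neq p$ (see \cite[Theorem 2.4]{DM} and \cite[IX]{SGA7}). This condition is unaffected by purely inseparable extensions.
\end{proof}

\subsection{Points on the generic curve}
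Let $g\geq 3$, and let $n$ be either $1$ or an integer $\geq 3$ prime to $p$. Write $C_\eta$ for the generic curve over $k(M_g[n])$.

The next lemma is a weak form of Franchetta's conjecture. It is due to Schr\"oer \cite{Schroer} for $n=1$, and to Hain \cite{Hain} in characteristic zero. We transfer Hain's argument to characteristic $p$.

\begin{lemma}\label{L:franchetta}
Every divisor of degree zero on $C_\eta$ has finite order in the Picard group.
\end{lemma}

\begin{proof}
Enlarging the field, we may assume $n\geq 3$. Let $M=M_g[n]$, let $J\to M$ be the universal Jacobian, and let $V_\ell$ be its rational Tate module for a prime $\ell\neq p$.

Over $\CC$, we have $\HH^0(M,V_\ell)=0$, and also $\HH^1(M,V_\ell)=0$ by \cite[Proposition 5.2]{Hain}. Now work over the strict henselization of $\ZZ$ at $p$. The direct image of $V_\ell$ on $\mathcal{M}_g$ is a lisse sheaf on the complement of a relative normal crossings divisor in a smooth proper Deligne--Mumford stack. It is tamely ramified, because the generic points of this divisor have characteristic zero. The specialization theorem for tame sheaves \cite[XIII]{SGA1} shows that both groups also vanish over $k$.

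The vanishing of $\HH^0$ implies that the generic fiber of $J$ has trivial $k$-trace. So $J(k(M))$ is finitely generated by the Lang--N\'eron theorem. It equals $J(M)$, since $M$ is smooth and $J$ is an abelian scheme. The Kummer sequence embeds $J(M)\otimes\QQ_\ell$ in $\HH^1(M,V_\ell)=0$.
\end{proof}

We need to bound the separable degree of a closed point, rather than its degree. For this we use the familiar degeneration to a chain of elliptic curves \cite{Welters}.

\begin{prop}\label{P:points}
Every closed point of $C_\eta$ has separable degree at least $(g-1)/2$.
\end{prop}

\begin{proof}
Suppose a closed point has separable degree $r$, with geometric points $P_1,\dots,P_r$. By Lemma \ref{L:franchetta}, there are positive integers $m,n_1,\dots,n_r$ such that
\begin{equation}\label{E:relation}
n_1P_1+\dots+n_rP_r\sim mK
\end{equation}
on the geometric generic curve, where $K$ is a canonical divisor. The existence of points satisfying \eqref{E:relation}, not necessarily distinct, is a closed condition on $M_g$. It therefore holds for every smooth curve of genus $g$ over an algebraically closed extension of $k$.

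Over such an extension $k'$, choose a chain of elliptic curves $E_1\cup\dots\cup E_g$. For $2\leq i\leq g-1$, let $a_i$ and $b_i$ be the points where $E_i$ meets $E_{i-1}$ and $E_{i+1}$. We arrange that each $a_i-b_i$ has infinite order. Smooth the chain over $k'[[t]]$.

After a finite base change, the generic fiber has rational points $P_j$ satisfying \eqref{E:relation}. The special fiber of the minimal regular model is our chain, with chains of rational curves inserted at the nodes. Each $P_j$ specializes to a smooth point of it. On this model,
\[
\mathcal{N}:=\O\Bigl(\sum n_jP_j\Bigr)\otimes\omega^{-m}\simeq\O(\Theta)
\]
for a divisor $\Theta$ supported on the special fiber.

Call an index $2\leq i\leq g-1$ \emph{empty} if no $P_j$ specializes to $E_i$. At least $g-2-r$ indices are empty. Fix one, and subtract a multiple of the fiber from $\Theta$ so that $E_i$ has coefficient zero. Let $u$ and $v$ be the coefficients of the components meeting $E_i$ at $a_i$ and $b_i$. Restricting $\mathcal{N}$ to $E_i$ gives
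\[
(u+m)a_i+(v+m)b_i\sim 0,
\]
and hence $u=v=-m$.

Let $Y_i$ be the part of the special fiber that precedes $E_i$. Let $\nu_i$ be the sum of the $n_j$ over the points specializing to $Y_i$. Computing the degree of $\mathcal{N}$ on $Y_i$ in two ways, we find $\nu_i-m(2i-3)=-u=m$. Thus
\[
\nu_i=2m(i-1).
\]
As $i$ runs over the empty indices, these numbers are distinct and lie strictly between $0$ and $\sum n_j=2m(g-1)$. The sets of points specializing to the corresponding $Y_i$ therefore form a strictly increasing chain of non-empty proper subsets of $\{1,\dots,r\}$. Such a chain has at most $r-1$ members. Hence $g-2-r\leq r-1$, as required.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

\begin{proof}[Proof of Main Theorem \ref{MT1}]
In the semi-stable case, Proposition \ref{P:semistable} and \eqref{E:chern} give
\[
(1-p^{-2})\kappa\leq 4\delta_S+4(g-1)b_S,
\]
which is Part (1). Part (2) is Proposition \ref{P:unstable}.
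\end{proof}

\begin{proof}[Proof of Main Theorem \ref{MT2}]
Let $Z$ be as in Proposition \ref{P:slope}. For Part (1), we apply Main Theorem \ref{MT1} with $S=\emptyset$. Recall that $\kappa>0$ and $\eps<1/4$.

If $\Omega^1_{C/k}$ is semi-stable, then
\[
\kappa\leq\tfrac{16}{3}\bigl(\tfrac{1}{32}\kappa+2(g-1)(h-1)\bigr).
\]
Thus $h\geq 2$ and $\kappa\leq\frac{64}{5}(g-1)(h-1)\leq\frac{8}{\eps}(g-1)(h-1)$.

If $\Omega^1_{C/k}$ is unstable and $x=\deg D_f/(2g-2)$ is at least $\eps$, then
\[
x^2\kappa\leq\tfrac12x^2\kappa+4x(g-1)(h-1).
\]
Again $h\geq 2$, and $\kappa\leq\frac{8}{x}(g-1)(h-1)\leq\frac{8}{\eps}(g-1)(h-1)$. This proves Part (1).

For Part (2), let $\FF_q$ be the constant field of $K$ and $h$ its genus. Let $C/K$ be one of the curves in question, and assume it is not in $Z$. If $C$ is isotrivial, its moduli point lies in the finite set $M_g(\FF_q)$.

Otherwise, let $C_1/K_1$ be given by Lemma \ref{L:descent}, and apply Part (1) over $\overline{\FF}_q$. In the second alternative, $D_f$ is Galois invariant by Remark \ref{R:canonical}, so it descends to $C_1$. Then $C$ has a closed point of degree less than $\eps(2g-2)$, contrary to our assumption. Hence $\kappa$ is bounded in terms of $g$ and $h$.

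The class $\kappa=12\lambda-\delta$ is ample on $\M_g$ \cite{Mumford}. The fields $K^{p^e}$ are the function fields of finitely many curves over $\FF_q$, up to isomorphism. Each of these curves has only finitely many $\FF_q$-morphisms of bounded degree to $\M_g$. So all the moduli points under consideration lie in the union of $Z$ with finitely many curves and points.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{MT3}]
We begin with Part (1). Put $L=k(\mathcal{B})$, and regard $k(T)$ and $k(M_g)\subset k(M_g[n])$ as subfields of $L$. Let $s$ be the separable degree of $L$ over $k(M_g[n])$. Fix an algebraic closure $\overline{L}$, and let $k'$ be the algebraic closure of $k(T)$ in it. The compositum $K=k'L$ is the function field of the geometric generic fiber of $\mathcal{B}\to T$.

The curve $C=C_\eta\otimes K$ is not in $Z$. It is not isotrivial over $k'$, because $k(M_g)$ has larger transcendence degree over $k$ than $k'$ does. It has semi-stable reduction everywhere: for $n=1$ this is our assumption, and for $n\geq 3$ it is Raynaud's criterion \cite[IX, 4.7]{SGA7}.

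Lemma \ref{L:descent} gives a curve $C_1$ over the separable closure $K_1$ of $k'\cdot k(M_g)$ in $K$. The field $K_1$ has genus at most $1$ over $k'$. Applying Main Theorem \ref{MT2} over $k'$, we obtain a non-zero effective divisor $D_f$ on $C_1$ of degree less than $\eps(2g-2)$.

The group $G=\Aut(\overline{L}/L)$ fixes $k(M_g)$ pointwise and preserves $k'$, $K$ and $K_1$. It therefore acts on $C_1$, which is the base change of the generic curve over $k(M_g)$. By Remark \ref{R:canonical}, it preserves the finite set
\[
D_f(\overline{L})\subset C_\eta(\overline{L}).
\]
Now $G$ has index $s$ in $\Aut\bigl(\overline{L}/k(M_g[n])\bigr)$. The orbit of a point of $D_f(\overline{L})$ under the larger group thus has fewer than $s\,\eps(2g-2)$ elements. By Proposition \ref{P:points}, it has at least $(g-1)/2$ elements. Hence $s>1/(4\eps)$. Taking $\mathcal{B}=\PP^1\times T$ gives the statement about unirulings.

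We turn to Part (2). Let $d=\lfloor\eps(2g-2)\rfloor$. For a smooth curve $C$ of genus $g$, consider the set
\[
\Sigma(C)=\bigcup_{D}\ \ker\bigl(\HH^1(C,T_C)\to\HH^1(C,T_C(D))\bigr),
\]
where $D$ runs over the effective divisors of degree $d$. Since $d<2g-2$, these kernels form a vector bundle of rank $d$ over the $d$-th symmetric power of $C$. Therefore $\dim\Sigma(C)\leq 2d$. By properness of the relative symmetric power, the sets $\Sigma(C)$ form a closed subset $\Sigma$ of the tangent bundle of $M_g[n]$.

Let $\varphi\colon\PP^N\dra M_g[n]$ be dominant, and let $y$ be a point where $\varphi$ is defined and $\varphi(y)$ does not lie over $Z$. Take a tangent vector $v$ at $y$ with $d\varphi(v)\neq 0$. The line through $y$ in the direction $v$ carries a fibration with non-zero Kodaira--Spencer class, which is semi-stable by Raynaud's criterion.

By Main Theorem \ref{MT2} and Proposition \ref{P:unstable}, the differential $d\varphi$ sends the tangent vector at the generic point of this line into $\Sigma$. As $\Sigma$ is closed, $d\varphi(v)\in\Sigma$. Thus the image of $d\varphi_y$ is contained in a fiber of $\Sigma$, and its dimension is at most $2d\leq 4\eps(g-1)$.
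\end{proof}

\end{document}
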